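\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{\mathbb{P}}
\def\KK{\mathbb{K}}
\def\ZZ{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\L{\mathcal{L}}
\def\C{\mathcal{C}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\indeg}{indeg}
\DeclareMathOperator{\HF}{HF}

\title{A maximal rank theorem for general projections of smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a smooth projective variety of dimension $r$ be embedded in $\PP^n$ by $n+1$ general sections of the $e$th power of a very ample line bundle. We prove that the image has maximal rank for all large $e$ when $n\ge 40r^4$, and we determine its Castelnuovo-Mumford regularity asymptotically for every $n\ge 2r+1$.
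\end{abstract}

\section{Introduction}

A subscheme of $\PP^n$ has \emph{maximal rank} if the restriction of forms to it is injective or surjective in each degree. Hartshorne and Hirschowitz \cite{HH} proved this for general unions of lines. It was established for general rational space curves by Hirschowitz \cite{Hir}, for general non-special curves by Ballico and Ellia \cite{BE}, and for general Brill-Noether curves by Larson \cite{Lar}. We know of no comparable theorem for general embeddings of varieties of higher dimension. For $\PP^r$ the problem is to find the Hilbert function of an algebra generated by general forms. This counterpart of Fr\"oberg's problem was studied by Boij and Conca \cite{BC}, who observed that the expected answer fails for eight quadrics in four variables. We show that, in large codimension, such failures disappear once the embedding is positive enough.

Throughout, $X$ is a smooth projective variety of dimension $r\ge1$ over an algebraically closed field $\KK$ of characteristic zero, and $L$ is a very ample line bundle on $X$. For $n\ge 2r+1$, let $X_e\subset\PP^n$ be the image of $X$ under $n+1$ general sections of $L^e$.

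\begin{theorem}\label{thm:main}
Let $n\ge 40r^4$. For all sufficiently large $e$, the variety $X_e$ has maximal rank. That is, for every $t\ge0$,
$$\HF(X_e,t)=\min\left\{\binom{n+t}{n},\ h^0(X,L^{et})\right\}.$$
\end{theorem}

In particular, $n+1\ge 40r^4+1$ general forms of large degree $e$ in $r+1$ variables generate an algebra with Hilbert function $\min\{\binom{n+t}{n},\binom{r+et}{r}\}$. We do not prove maximal rank for $2r+1\le n<40r^4$. In that range we obtain it outside a window of degrees whose relative width tends to zero, as the next statement shows. For comparison, the general regularity bound for smooth varieties \cite{BEL} is linear in the degree.

\begin{proposition}\label{prp:asymptotic}
Let $n\ge 2r+1$. As $e\to\infty$, both $\indeg(I_{X_e})$ and $\reg(I_{X_e})$ are asymptotic to
$$\tau=\left(\frac{n!}{r!}\,\deg X_e\right)^{1/(n-r)}.$$
\end{proposition}

Our starting point is the method by which Hong, Huang and Tsakiris \cite{HHT1,HHT2} bound the regularity of subspace arrangements. They push a batch of components into a hyperplane and follow the product of their ideals, whose residual is supported where the components meet. They then bound the regularity of a trace by adding those of its special part and its general part. We first break $X$ into an arrangement of many disjoint pieces attached to a thin skeleton, and then apply both steps to this arrangement. We use the product ideal only for pairs of pieces, where it gives the embedded points of \cite{HH}, and these make the counts exact. The strategy of ending a Horace induction with free points comes from \cite{AH}.

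We collect preliminaries in \S\ref{sec:prelim}, prove Theorem \ref{thm:main} in \S\ref{sec:main}, and prove Proposition \ref{prp:asymptotic} in \S\ref{sec:asymptotic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

We write $S$ for the coordinate ring of the projective space under discussion and $[S]_u$ for its part of degree $u$. Sections $x_0,\dots,x_m$ of a line bundle $\L$ on a projective scheme $Z$ give a linear map $[S]_u\to H^0(Z,\L^u)$. We call the sections, or $Z$ itself, \emph{$u$-normal} if this map is surjective. We set $c=n-r$ and $D=L^r$. Implied constants never depend on $e$.

\subsection{Regularity and projections}

We use two standard facts.

First, let $Z\subset\PP^m$ have dimension at most $r$ and satisfy $H^i(\O_Z(u))=0$ for all $i,u\ge1$. If $Z$ is $u$-normal for some $u>r$, then $I_Z$ is $(u+1)$-regular. Hence $Z$ is normal in all higher degrees, and its ideal sheaf is generated by forms of degree $u+1$.

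Second, suppose that the secant variety of a projective scheme and the union of its embedded Zariski tangent spaces both have dimension at most $m$. Then a general projection to $\PP^m$ is a closed embedding.

\subsection{Degenerations}

A \emph{degeneration} of a graded algebra $R$ is an algebra obtained from $R$ by passing, one or more times, to the associated graded algebra of a multiplicative filtration. It has the same Hilbert function as $R$. By semicontinuity, the rank of $[S]_u\to R_u$ for general $x_0,\dots,x_m\in R_1$ cannot increase under degeneration.

\begin{proposition}[Theorems 15.20 and 15.23 in \cite{Eis}]\label{prp:gin}
The initial space of a general linear translate of $V\subseteq[S]_u$ is strongly stable: its monomials stay in it when a factor $x_i$ is replaced by $x_{i'}$ with $i'<i$.
\end{proposition}

\subsection{Disjoint unions}

Let $G$ be the group of linear substitutions of $x_0,\dots,x_m$ that preserve the ideal $(x_0)$. Fix $u$ and $N$. A \emph{family} will be an irreducible $G$-stable family of maps from reduced projective schemes to $\PP^m$. We require its general member to be $u$-normal, to have $h^0(\L^u)\le N$, and to have no component mapped into $x_0=0$.

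The next statement is the stationarity argument of \AA dlandsvik \cite{Adl} and of Taveira Blomenhofer and Casarotti \cite{TC}. We include the proof because $[S]_u$ is not irreducible under $G$.

\begin{proposition}\label{prp:stationary}
Let $Z$ be a disjoint union of independently chosen general members of at most $l$ families. Put $\kappa=h^0(Z,\L^u)$ and $\lambda=\dim[S]_u$.
\begin{enumerate}
\item[(i)] If $\kappa<\lambda-lN^2$, then $Z$ is $u$-normal.
\item[(ii)] If $\kappa>\lambda+lN^2$, then no non-zero form of degree $u$ vanishes on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each member defines a subspace of $[S]_u^*$, and $Z$ is $u$-normal exactly when these subspaces are independent. Suppose they are not. Let $Z^+$ be obtained by adding $N$ general members of each family. We claim that no non-zero form of degree $u$ vanishes on $Z^+$.

One subspace $F$ meets the span $W_0$ of the others non-trivially. Let $W_a$ be the span of $W_0$ and of $a$ further members of each family. The numbers $\dim(F\cap W_a)$, $0\le a\le N$, are non-decreasing and lie in $[1,N]$. So $F\cap W_a=F\cap W_{a+1}$ for some $a<N$.

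Adding one general member therefore leaves $F\cap W_a$ unchanged. By symmetry, so does exchanging a member of $W_a$ for a new general one of the same family. After exchanging them all, we see that $F\cap W_a$ depends only on $F$. As $F$ varies, these intersections span a non-zero $G$-submodule of $[S]_u^*$, which lies in the general $W_a$. Hence the forms vanishing on $Z^+$ lie in a proper $G$-submodule of $[S]_u$.

A form not divisible by $x_0$ generates $[S]_u$ under $G$: scale $x_0$ to zero, apply $\mathrm{GL}_m$, and then substitute $x_i\mapsto x_i+a_ix_0$. So every form vanishing on $Z^+$ is divisible by $x_0$. But if $x_0^iP$ vanishes on $Z^+$ with $x_0\nmid P$, then so does $x_1^iP$. This proves the claim.

The claim gives $\kappa+lN^2\ge\lambda$, which proves (i). For (ii), discard the families with fewer than $N$ members, and delete $N$ members from each of the others. What remains has $h^0(\L^u)>\lambda$, so it is not $u$-normal, and the claim applies to it.
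\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The results of \S\ref{sub:algebra}--\S\ref{sub:finite} do not use the hypothesis $n\ge40r^4$.

\subsection{Reduction to two degrees}

For $\tau/2\le t\le2\tau$, Riemann-Roch gives
$$\delta(t):=\binom{n+t}{n}-h^0(X,L^{et})=\frac{t^r(t^c-\tau^c)}{n!}+O(\tau^{n-1}).$$
So there is $t_0=\tau+O(1)$ with $\delta(t_0-1)<0\le\delta(t_0)$. Injectivity in degree $t_0-1$ implies injectivity in lower degrees, and surjectivity in degree $t_0$ implies surjectivity in higher degrees. It therefore suffices to prove maximal rank for $t\in\{t_0-1,t_0\}$. For these values, $e$ has order $t^{c/r}$ and $\delta:=\delta(t)=O(t^{n-1})$.

\subsection{The algebras $R(\C)$}\label{sub:algebra}

Choose general $z_0,\dots,z_r\in H^0(X,L)$, and let $X^{(s)}$ be the zero locus of $z_1,\dots,z_s$. It is smooth of dimension $r-s$, and $X^{(r)}$ consists of $D$ points where $z_0\ne0$. Fix $a\ge1$ such that, for all $j\ge a$ and all $s$:
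\begin{itemize}
\item $L^j$ has no higher cohomology on $X^{(s)}$;
\item $H^0(X,L^j)\to H^0(X^{(s)},L^j)$ is onto, with kernel $\sum_{i\le s}z_iH^0(X,L^{j-1})$.
\end{itemize}
Put $E=e-a$ and $\Delta=\{0\le y_1\le\dots\le y_r\le E\}\subset\mathbb{R}^r$. For $y\in u\Delta$, let $s(y)$ be the number of coordinates of $y$ smaller than $uE$.

A \emph{grid} is a set of integers in $[0,E]$ containing $0$ and $E$. The hyperplanes $y_i=\beta$, with $\beta$ in the grid, cut $\Delta$ into polytopes, whose faces we call \emph{cells}. Each cell is a product of dilated unimodular simplices. A \emph{complex} $\C$ is a set of cells closed under taking faces, and $|\C|$ is its support. For $u\ge1$ define
$$R(\C)_u=\bigoplus_{y\in u|\C|\cap\ZZ^r}H^0\big(X^{(s(y))},L^{au}\big)\,\chi^y .$$
The product of $f\chi^y$ in degree $u$ and $f'\chi^{y'}$ in degree $u'$ is $ff'\chi^{y+y'}$ if $y/u$ and $y'/u'$ lie in a common cell of $\C$, and is zero otherwise. Here $ff'$ is restricted to $X^{(s(y+y'))}$, which makes sense because $s(y+y')=\max\{s(y),s(y')\}$.

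\begin{lemma}\label{lem:degeneration}
If $\C'$ is the subdivision of $\C$ by a finer grid, then $R(\C')$ is a degeneration of $R(\C)$. If $|\C|=\Delta$, then $R(\C)$ is a degeneration of $\bigoplus_u H^0(X,L^{eu})$.
\end{lemma}

\begin{proof}
The first assertion is the usual degeneration by a regular subdivision \cite{Stu}. Give $\chi^y$ in degree $u$ the weight $\sum_{i,\beta}\min\{y_i,u\beta\}$, with $\beta$ running over the finer grid. This weight is superadditive, and additive precisely on common cells.

For the second assertion we may now assume that the grid is $\{0,E\}$. For $y\in u\Delta\cap\ZZ^r$ put
$$z^y=z_1^{y_1}z_2^{y_2-y_1}\cdots z_r^{y_r-y_{r-1}},\qquad F_y=z^yH^0(X,L^{eu-y_r}).$$
The spaces $F_{\ge y}=\sum_{y'\ge y}F_{y'}$, for the lexicographic order, form a multiplicative filtration.

Let $s=s(y)$ and $i\le s$. Then $z^yz_iH^0(X,L^{eu-y_r-1})\subseteq F_{y'}$, where $y'$ is obtained from $y$ by raising $y_i,\dots,y_s$ by one. Hence $F_{\ge y}/F_{>y}$ is a quotient of $H^0(X^{(s)},L^{eu-y_r})$. If $s<r$, the exponent is $au$. If $s=r$, we reduce it to $au$ by dividing by a power of $z_0$. These identifications respect products, so $R(\C)$ surjects onto the associated graded algebra. Finally, repeated use of
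$$h^0(X^{(s)},L^j)=h^0(X^{(s)},L^{j-1})+h^0(X^{(s+1)},L^j)\qquad (j>au)$$
gives $\dim R(\C)_u=h^0(X,L^{eu})$. So the surjection is an isomorphism.
\end{proof}

\subsection{The arrangements $Y(\C)$}

Let $\PP$ be the projective space with coordinates $\chi^y$, $y\in\Delta\cap\ZZ^r$. Each cell $\sigma$ defines a toric variety $P_\sigma\subset\PP$, which is a product of projective spaces. Its toric boundary $\partial P_\sigma$ is anticanonical, hence nef. With $s(\sigma)$ the value of $s(y)$ on the relative interior of $\sigma$, put
$$\Sigma_\sigma=X^{(s(\sigma))}\times P_\sigma,\qquad \partial\Sigma_\sigma=X^{(s(\sigma))}\times\partial P_\sigma .$$
Let $Y(\C)\subset X\times\PP$ be the reduced union of the $\Sigma_\sigma$, $\sigma\in\C$, and let $\L=L^a\boxtimes\O(1)$. Since $\dim\sigma\le s(\sigma)$, we have $\dim Y(\C)\le r$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(i)] If $\sigma$ is a maximal cell of $\C$, the ideal sheaf of $Y(\C\setminus\{\sigma\})$ in $Y(\C)$ is $\O_{\Sigma_\sigma}(-\partial\Sigma_\sigma)$.
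\item[(ii)] For $u\ge1$ we have $H^0(Y(\C),\L^u)=R(\C)_u$, and the higher cohomology vanishes.
\item[(iii)] For $m\ge2r+1$, general sections $x_0,\dots,x_m$ of $\L$ embed $Y(\C)$ in $\PP^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $\partial\Sigma_\sigma$ lies in $Y(\C\setminus\{\sigma\})$. Its ideal in $\Sigma_\sigma$ is generated by the monomials interior to multiples of $\sigma$, and these vanish on all other $\Sigma_{\sigma'}$. This gives (i). By the K\"unneth formula, $\L^u(-\partial\Sigma_\sigma)$ has no higher cohomology on $\Sigma_\sigma$. Its sections are the summands of $R(\C)_u$ with $y$ in the relative interior of $u\sigma$. So (ii) follows by induction on the number of cells.

For (iii) it suffices to show that the embedded tangent spaces sweep out a set of dimension at most $2r$. Consider the points $(x,p)$ with $p$ in the open orbit of $P_\sigma$ and $x\in X^{(s')}\setminus X^{(s'+1)}$, where $s'\ge s:=s(\sigma)$ and $X^{(r+1)}=\emptyset$. They form a set of dimension $r-s'+\dim\sigma$.

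Let $v$ be the vertex of $\sigma$ at which all coordinates are minimal, and split $v$ into runs of equal entries. For a run of length $l$ and $1\le i\le l$, let $\alpha_i$ be the vector raising its last $i$ entries by one, and $\omega_i$ the vector lowering its first $i$ entries by one. The lattice points of the tangent cone at $v$ of any cell are generated by some of these vectors. Moreover, $\alpha_i$ and $\omega_{i'}$ occur in the same cone only if $i+i'\le l$. The corresponding monomials are thus affine coordinates for $\bigcup P_{\sigma'}$ on the chart $\chi^v\ne0$.

Every edge of $\sigma$ at $v$ has a direction $\alpha_i$. Its monomial is invertible near $p$, so that of $\omega_{l+1-i}$ vanishes there. The runs below $E$ therefore leave at most $2s-\dim\sigma$ coordinates. The run at $E$ has only the vectors $\omega_i$, and the monomial of $\omega_i$ is supported over $X^{(s+i)}$. This run leaves at most $s'-s$ coordinates. Near $(x,p)$ the scheme $Y(\C)$ lies over $X^{(s)}$, which has dimension $r-s$. The tangent space thus has dimension at most $r+s'-\dim\sigma$, as required.
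\end{proof}

\subsection{Adding regularities}

\begin{lemma}\label{lem:adding}
Let $Z=A\cup B$ be a projective scheme of dimension at most $r$. Suppose that the ideal sheaf of $A$ in $Z$ is $\O_B(-\partial)$, for an effective Cartier divisor $\partial$ on $B$. Let a map $Z\to\PP^m$ embed $A$, with a $\rho$-regular ideal $I_A$ that generates $\O_B(-\partial)$ on $B$. If $u\ge\rho$, $B$ is $(u-\rho)$-normal, and
$$H^i\big(B,\L^{u-(i+1)\rho}(i\partial)\big)=0\qquad(1\le i\le r),$$
then $Z$ is $u$-normal.
\end{lemma}

\begin{proof}
Take $r+1$ general forms in $[I_A]_\rho$. They generate the invertible sheaf $\L^\rho(-\partial)$ on $B$. Their Koszul complex and the vanishing hypothesis show that
$$H^0(B,\L^{u-\rho})^{r+1}\longrightarrow H^0(B,\L^u(-\partial))$$
is onto. So $[I_A]_\rho[S]_{u-\rho}$ surjects onto the sections of $\L^u$ on $Z$ that vanish on $A$. Since $A$ is $u$-normal, so is $Z$.
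\end{proof}

\begin{proposition}\label{prp:sublinear}
Let $m\ge2r+1$, and suppose that $|\C|$ contains $v\ge1$ lattice points. Then the general embedding of $Y(\C)$ in $\PP^m$ has regularity $O(v^{1/(m-r)})$. The implied constant depends only on $X$, $L$, $a$ and $m$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:degeneration} and \ref{lem:geometry}, we may assume that the grid consists of all integers in $[0,E]$. There are then $O(v)$ cells, each meeting boundedly many others, and the pairs $(\Sigma_\sigma,\L)$ have finitely many isomorphism types. Partition the cells into boundedly many classes, each consisting of pairwise disjoint cells of one dimension and one type. Order the classes by the dimension of their cells.

Let $B$ be the union of the $\Sigma_\sigma$ in one class. The restriction $R(\C)_1\to H^0(B,\L)$ is onto, so these $\Sigma_\sigma$ are embedded generally and independently. Each is $u$-normal beyond a fixed degree and has $h^0(\L^u)=O(u^r)$. As $m>2r$, Proposition \ref{prp:stationary}(i) shows that $B$ is $u$-normal once $u$ exceeds a constant multiple of $v^{1/(m-r)}$.

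Now add the classes one at a time using Lemma \ref{lem:adding}. Its hypotheses on ideals follow from Lemma \ref{lem:geometry}. The required vanishing holds for $u>(r+1)\rho$, by the K\"unneth formula. Each step multiplies the bound by a constant, and the number of steps is bounded.
\end{proof}

The box $(\PP^1)^r$ with $\O(b,\dots,b)$ is a component of some $Y(\C)$ with $v=(b+1)^r$. Hence, for $m\ge 2r+1$,
\begin{equation}\label{eq:box}
\text{its general embedding in $\PP^m$ has regularity } O(b^{r/(m-r)}).
\end{equation}

\subsection{Finite sets and arbitrary linear systems}\label{sub:finite}

\begin{lemma}\label{lem:finite}
Let $Z$ be a finite reduced scheme and $W$ a space of sections of a line bundle $\L$ on $Z$. Let $1\le g\le m$ and $j\ge1$, and suppose that $g+1$ general elements of $W$ are $j$-normal. If $V\subseteq[S]_u$ satisfies $\dim V>(u+1)^gj^m$, then $V\to H^0(Z,\L^u)$ is onto for general $x_0,\dots,x_m\in W$.
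\end{lemma}

\begin{proof}
The general rank is unchanged by linear substitutions in $V$, and it cannot increase in a limit. By Proposition \ref{prp:gin}, we may assume that $V$ is a strongly stable monomial space. At most $(u+1)^gj^m$ monomials of degree $u$ have degree less than $j$ in $x_g,\dots,x_m$. So some monomial of $V$ has degree at least $j$ in these variables. Strong stability then gives a monomial $P$ with $P\cdot\KK[x_0,\dots,x_g]_j\subseteq V$. For general sections, $P$ vanishes nowhere on $Z$, and this subspace already surjects.
\end{proof}

\subsection{The skeleton and the pieces}

From now on $n\ge40r^4$ and $t\in\{t_0-1,t_0\}$ is large. Put
$$b=t^{r+1},\quad N=(bt+1)^r,\quad M=(2r+3)N^2+1,\quad Q=\lceil t^{c/(2r)}\rceil,\quad g=r+4r^2(r+1).$$
Since $g\le9r^3$, $c>36r^4$ and $E$ has order $t^{c/r}$, we have
\begin{equation}\label{eq:sizes}
M+t^{g+c/(4r)}=o(Q),\qquad Q+b=o(E/b),\qquad Qt^r=o(t^{c-1}).
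\end{equation}

Starting from $0$, place in $[0,E-1]$ first $(r+1)Q$ \emph{short} intervals of length $r+2$, and then as many \emph{long} intervals of length $b$ as fit. Leave a gap of length one between consecutive intervals. Their endpoints and $E$ form our grid. Let $Y$ be the arrangement of all its cells. By Lemma \ref{lem:degeneration}, it suffices to prove that $Y$ has maximal rank in degree $t$. We single out two kinds of components of $Y$.
\begin{itemize}
\item A cell whose coordinates range over $r$ distinct long intervals gives $D$ \emph{large pieces}. Each is $(\PP^1)^r$, with $\L=\O(b,\dots,b)$ and $\L(-\partial)=\O(b-2,\dots,b-2)$.
\item A cell whose coordinates all range over one short interval gives $D$ \emph{small pieces}. Each is $\PP^r$, with $\L=\O(r+2)$ and $\L(-\partial)=\O(1)$.
\end{itemize}
The pieces are pairwise disjoint, and sections of $\L$ on $Y$ can be prescribed independently on them. The remaining cells form a complex, whose arrangement $A$ we call the \emph{skeleton}. Its support contains
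$$O\big(E^{r-1}(Q+E/b+b)\big)=O(t^{c-r-1})$$
lattice points. Therefore
\begin{equation}\label{eq:skeleton}
h^0(A,\L^t)=O(t^{c-1}),
\end{equation}
and by Proposition \ref{prp:sublinear} the general embedding of $A$ in $\PP^c$ has regularity $\rho=o(t)$.

For a piece $T$, let $T^d$ be the intersection of $r-d$ general divisors in $|\L(-\partial T)|$. It is smooth of dimension $d$ and transverse to $\partial T$. If $T$ is small, then $T^0$ is one point. A \emph{glued pair} consists of two small pieces in which two points outside the boundaries are identified, together with the fibers of $\L$ at these points.

\begin{lemma}\label{lem:pieces}
Let $Z$ be some $T^d$ or a glued pair.
\begin{enumerate}
\item[(i)] For $u>r$ and $j\ge-1$, the bundle $\L^u(j\partial)$ has no higher cohomology on $Z$.
\item[(ii)] For $t/2\le u\le t$ we have $h^0(Z,\L^u)\le N$, and $g+1$ general sections of $\L$ on the piece, or on the pair, are $u$-normal on $Z$.
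\item[(iii)] If $T$ is large and $u=(1+o(1))t$, then $h^0(T^d,\L^u)$ and $h^0(T^d,\L^u(-\partial))$ both equal $(1+o(1))\,r!\,b^rt^d/d!$.
\item[(iv)] $h^0(Z,\L^{t-2})\ge(1-2r/t)\,h^0(Z,\L^{t-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the range of (i), all terms of the twisted Koszul resolution of $T^d$ are sums of nef line bundles on $T$. This gives (i) for $T^d$, and shows that $H^0(T,\L^u)\to H^0(T^d,\L^u)$ is onto. For a glued pair, use in addition that sections surject onto the fiber at the glued point.

By \eqref{eq:box}, a large piece has regularity $O(t^{1/(4r)})$ in $\PP^g$. Small pieces and glued pairs do not depend on $t$. This proves (ii).

For a large piece,
$$h^0(T^d,\L^u)=\sum_i(-1)^i\binom{r-d}{i}\big(ub-i(b-2)+1\big)^r .$$
After division by $b^r$, this is a polynomial in $u$ of degree $d$. Its coefficients are bounded, and the leading one tends to $r!/d!$. The same holds for $\L^u(-\partial)$. This gives (iii) and (iv) for large pieces. In the other cases, (iv) concerns a fixed polynomial of degree at most $r$.
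\end{proof}

\subsection{Pushing into a hyperplane}

We assign to each piece a \emph{level} in $\{0,\dots,r\}$. Level $j$ receives $DQ$ small pieces and $k_j$ large ones. For $1\le j\le r$, we select $q_j\le Q/2$ disjoint pairs of small pieces of level $j$, and we put $q_0=0$. The numbers $k_j$ and $q_j$ are chosen in \S\ref{sub:levels}.

Let $Z_j$ be the union of $A$, of the pieces of level greater than $j$, and of $T^{r-j+i}$ for every piece $T$ of level $i\le j$. In $Z_j$ we glue the $q_j$ selected pairs of level $j$. Thus $Z_0=Y$. Map $Z_j$ to $\PP^{n-j}$ by general sections $x_j,\dots,x_n$ of $\L$ on $Y$ compatible with this gluing. Let $\mu_j$ be the rank of $[S]_t\to H^0(Z_j,\L^t)$.

For $j<r$, let $B_j\subset Z_j$ be the disjoint union of the parts coming from levels at most $j$, and put $\kappa_j=h^0(B_j,\L^{t-1})$. Map $B_j$ to $\PP^{n-j}$ in the same way, except that $x_j$ is now general among the sections vanishing on the boundaries of the pieces. Let $\nu_j$ be the rank of
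$$[S]_{t-1}\longrightarrow H^0(B_j,\L^{t-1})\oplus\KK^{q_{j+1}},$$
where the second summand is evaluation at general points of the hyperplane $x_j=0$.

\begin{lemma}\label{lem:horace}
For $0\le j<r$ we have $\mu_j\ge\nu_j+\mu_{j+1}$.
\end{lemma}

\begin{proof}
Let $Z'$ be obtained from $Z_j$ by gluing the selected pairs of level $j+1$ as well. For each such pair let $p,p'$ be the two points, and trivialize their common fiber. Take $x_{j+1},\dots,x_n$ general and compatible with $Z'$.

Let $x$ be zero on $A$ and on the pieces of level greater than $j$. On the other pieces, let $x$ be a general section vanishing on the boundary and compatible with the gluing. Let $\xi$ be supported on the first members of the new pairs, vanishing on their boundaries, with $\xi(p)=1$. Specialize $x_j$ to $x+\varepsilon\xi$.

The differences of values at $p$ and $p'$ give a splitting
$$H^0(Z_j,\L^t)\cong H^0(Z',\L^t)\oplus\KK^{q_{j+1}}.$$
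For a form $F$, such a difference is
$$F\big(\varepsilon,x_{j+1}(p),\dots,x_n(p)\big)-F\big(0,x_{j+1}(p),\dots,x_n(p)\big).$$
Divide these coordinates by $\varepsilon$ and let $\varepsilon$ tend to $0$. We obtain a map $\phi$ of rank at most $\mu_j$, whose last coordinates are the values of $\partial F/\partial x_j$ at the images of the points $p$. (These coordinates record the residual of the product ideal. If the two pieces have ideals $I,I'$ in the hyperplane, then $(x_j,I)(x_j,I'):x_j=(x_j)+I+I'$.)

The zero scheme of $x$ on $Z'$ is $Z_{j+1}$. By Lemma \ref{lem:pieces}(i), the sequence
$$0\to H^0(B_j,\L^{t-1})\xrightarrow{\ x\ }H^0(Z',\L^t)\to H^0(Z_{j+1},\L^t)\to0$$
is exact. The map $\phi$ sends $x_j[S]_{t-1}$ into $xH^0(B_j,\L^{t-1})\oplus\KK^{q_{j+1}}$. It does so with rank $\nu_j$, because the images of the points $p$ are general in the hyperplane and independent of the map on $B_j$.

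On the quotients, $\phi$ induces the restriction map of $Z_{j+1}\to\PP^{n-j-1}$. The gluing conditions of level $j$ do not constrain this map, since they can be met by adding multiples of $x$ on individual pieces. So the induced map has rank $\mu_{j+1}$.
\end{proof}

\subsection{Choosing the levels}\label{sub:levels}

Put $\lambda_j=\binom{n-j+t-1}{n-j}$ for $j<r$, and $\lambda_r=\binom{c+t}{c}$. Then $\sum_j\lambda_j=\binom{n+t}{n}$. Define $\gamma_0,\dots,\gamma_r$ by
$$\sum_{i\le j}\frac{\gamma_i}{(r-j+i)!}=\frac1{(n-j)!}\qquad(0\le j\le r).$$
We have $0<\gamma_j\le r!/(n-j)!$. Indeed, by induction the term $i=j-l$, $l\ge1$, is positive and at most $(r/c)^l/(n-j)!$, and $\sum_{l\ge1}(r/c)^l<1$.

\begin{lemma}\label{lem:levels}
The levels and pairs can be chosen so that $r!\,b^rk_j=(\gamma_j+o(1))t^{c-j}$ for all $j$, $M+N\le q_j<M+2N$ for $j\ge1$, and
$$\kappa_0+q_1=\lambda_0-\delta,\qquad \kappa_j+q_{j+1}=\lambda_j\quad(0<j<r),\qquad h^0(Z_r,\L^t)=\lambda_r .$$
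\end{lemma}

\begin{proof}
The number $\kappa_j$ depends only on $k_0,\dots,k_j$ and $q_j$. Raising $k_j$ by one increases it by at most $N$. So for $j=0,\dots,r-1$ in turn, we can choose an integer $k_j$ and $q_{j+1}\in[M+N,M+2N)$ satisfying the $j$th equation. By \eqref{eq:sizes}, we have $q_{j+1}\le Q/2$, and the small pieces contribute negligibly. The asymptotic formula for $k_j$ follows from Lemma \ref{lem:pieces}(iii) and $\delta=O(t^{n-1})$.

Let $k_r$ be the total number of large pieces minus $\sum_{j<r}k_j$. We must show that it is positive. For every piece $T$ and every $i$, the restriction sequences give
$$h^0(T,\L^t(-\partial))=h^0(T^i,\L^t(-\partial))+\sum_{d>i}h^0(T^d,\L^{t-1}).$$
Substitute this into $\sum_j\lambda_j-\delta=h^0(A,\L^t)+\sum_Th^0(T,\L^t(-\partial))$, and subtract the $r$ equations already obtained. With $T$ a large piece and $U$ a small one, we find
$$\lambda_r=h^0(A,\L^t)-q_r+\sum_{i=0}^r\Big(k_i\,h^0(T^i,\L^t(-\partial))+DQ\,h^0(U^i,\L^t(-\partial))\Big).$$
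By \eqref{eq:sizes}, \eqref{eq:skeleton} and Lemma \ref{lem:pieces}(iii), this gives the asymptotic formula for $k_r$. Thus all $k_j$ are positive, and the right-hand side is $h^0(Z_r,\L^t)$.
\end{proof}

\subsection{The residuals}

\begin{lemma}\label{lem:residuals}
For $0\le j<r$ we have $\nu_j=\min\{\lambda_j,\ \kappa_j+q_{j+1}\}$.
\end{lemma}

\begin{proof}
The scheme $B_j$ consists of independent general members of at most $2r+3$ families: the $T^d$ for large $T$, the $T^d$ for small $T$, and the glued pairs. These families are stable under the substitutions preserving $(x_j)$. By Lemma \ref{lem:pieces}(ii), applied to $g+1$ of the sections $x_{j+1},\dots,x_n$, Proposition \ref{prp:stationary} applies to them in degrees $t-1$ and $t-2$.

Put $w=\lambda_j-\kappa_j$, and suppose first that $M\le w\le q_{j+1}+N$. By Proposition \ref{prp:stationary}(i), the forms of degree $t-1$ vanishing on $B_j$ make up a space $V$ of dimension $w$. By Lemma \ref{lem:pieces}(iv),
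$$h^0(B_j,\L^{t-2})-\dim[S]_{t-2}\ \ge\ \left(\frac{n-j}{n-j+t-1}-\frac{2r}{t}\right)\lambda_j-w\ >\ M.$$
By Proposition \ref{prp:stationary}(ii), no non-zero form of degree $t-2$ vanishes on $B_j$. Hence $V$ restricts injectively to the hyperplane $x_j=0$. General points of this hyperplane then impose independent conditions on $V$ until nothing is left. This proves the lemma in this case, which includes all $j>0$.

Now let $j=0$. If $w>q_1+N$, add general members of the family of large pieces until $q_1<w\le q_1+N$. The enlarged map is onto by the first case, and so is the original one. If $w<M$, delete large pieces until $M\le w<M+N\le q_1$. The smaller map is injective by the first case, and so is the original one.
\end{proof}

\subsection{The last trace}

\begin{lemma}\label{lem:trace}
$\mu_r=\lambda_r$.
\end{lemma}

\begin{proof}
Let $B\subset Z_r$ be the union of the parts of positive level. The rest of $Z_r$ consists of $A$ and of the finite sets $T^0$ for $T$ of level zero. These sets are disjoint from $A\cup B$.

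Since $\rho=o(t)$, Lemmas \ref{lem:pieces} and \ref{lem:levels} give
$$h^0(B,\L^{t-\rho})=\left(\frac1{c!}-\gamma_0+o(1)\right)t^c,\qquad \dim[S]_{t-\rho}=\left(\frac1{c!}+o(1)\right)t^c .$$
So $B$ is $(t-\rho)$-normal by Proposition \ref{prp:stationary}(i).

For each piece $T$, the sections $x_r,\dots,x_n$ are general on $A\cup T$, because a gluing condition can be met on the partner of $T$. They therefore embed $A\cup T$, by Lemma \ref{lem:geometry}(iii). It follows that $I_A$ generates $\O_B(-\partial)$. By Lemmas \ref{lem:adding} and \ref{lem:pieces}(i), $A\cup B$ is $t$-normal.

Next add the sets $T^0$ for the large pieces $T$ of level zero, one at a time. Suppose that the scheme built so far is $t$-normal, and let $V$ be the space of forms of degree $t$ vanishing on it. We have $h^0(Z_r,\L^t)=\lambda_r$, and the small pieces of level zero are still missing. Hence $\dim V\ge Q$.

We may add arbitrary elements of $W=H^0(T,\L(-\partial T))$ to $x_r,\dots,x_n$ without changing $V$. Scale these elements to infinity. By semicontinuity, it is enough to show that $T^0$ imposes independent conditions on $V$ when it is mapped by general elements of $W$. By \eqref{eq:box} and the Koszul resolution of $T^0$, any $g+1$ general elements of $W$ are $j$-normal on $T^0$ for some $j=O(t^{1/(4r)})$. By \eqref{eq:sizes}, we have $(t+1)^gj^c<Q$. So Lemma \ref{lem:finite} applies, and $t$-normality is preserved.

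Finally, the small pieces of level zero contribute independent general points of $\PP^c$. Their number equals the dimension of the remaining space of forms, so they reduce it to zero.
\end{proof}

Lemmas \ref{lem:horace}--\ref{lem:trace} give
$$\mu_0\ \ge\ \min\{\lambda_0,\lambda_0-\delta\}+\sum_{j=1}^r\lambda_j=\min\left\{\binom{n+t}{n},\ h^0(X,L^{et})\right\}.$$
Thus $Y$ has maximal rank in degree $t$, and Theorem \ref{thm:main} is proved. \qed

\section{Proof of Proposition \ref{prp:asymptotic}}\label{sec:asymptotic}

\subsection{Pieces of fixed size}

Fix $0<\varepsilon<1$ and an integer $b$, large in terms of $\varepsilon$. Form the grid of \S\ref{sec:main} with long intervals of this fixed length $b$ and no short intervals. Let $B$ be the union of the large pieces and $A$ the skeleton.

There are $D\binom{\lfloor E/(b+1)\rfloor}{r}$ pieces, each with $h^0(\L^u)=(bu+1)^r$. So for $u$ of order $\tau$,
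$$\frac{h^0(B,\L^u)}{\dim[S]_u}=(1+o(1))\left(\frac{b}{b+1}\right)^r\left(\frac{\tau}{u}\right)^c .$$
Each piece is $u$-normal for large $u$. The margin $(bu+1)^{2r}$ in Proposition \ref{prp:stationary} is $o(u^n)$, because $n>2r$.

\subsection{The two bounds}

Let $e$ be large. By Proposition \ref{prp:stationary}(ii), no non-zero form of degree $\lfloor(1-\varepsilon)\tau\rfloor$ vanishes on $B$. By Lemma \ref{lem:degeneration},
$$\indeg(I_{X_e})\ge(1-\varepsilon)\tau .$$

By Proposition \ref{prp:stationary}(i), $B$ is $u$-normal for $u=\lceil(1+\varepsilon)\tau\rceil$. The support of the skeleton contains $O(E^r/b)$ lattice points, with a constant independent of $b$ once $E\ge b^2$. By Proposition \ref{prp:sublinear}, $A$ has regularity $\rho=O(b^{-1/c}\tau)$. For $b$ large, we therefore have $(r+1)\rho\le\varepsilon\tau$. Lemma \ref{lem:adding} now shows that $A\cup B$ is $(u+\rho)$-normal. By Lemma \ref{lem:degeneration}, so is $X_e$, whence
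$$\reg(I_{X_e})\le(1+2\varepsilon)\tau+2 .$$
Since $\indeg(I_{X_e})\le\reg(I_{X_e})$ and $\varepsilon$ is arbitrary, the proposition follows. \qed

\end{document}
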